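\documentclass[12pt,centertags]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,a4}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cZ}{\mathscr{Z}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\overline\partial}
\newcommand{\one}{\mathbf{1}_+}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
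\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[The global Hartogs phenomenon]{On the global Hartogs phenomenon and the theorem of Harvey-Lawson in compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a compact, oriented, maximally complex submanifold of $\CP^N$ which is locally a boundary, for instance a real-analytic one, bounds a holomorphic chain as soon as its real dimension exceeds $N$. This bound is optimal. In an arbitrary compact K\"ahler manifold the same conclusion holds in real dimension at least three under a topological condition, which is satisfied when the first Betti number of the submanifold vanishes. No pseudoconvexity is assumed.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

This paper deals with the following real submanifolds.

\begin{defn}\label{def}
Let $(Y,J)$ be a complex manifold and $M\subset Y$ a compact, connected, oriented, smooth submanifold of real dimension $2p-1$, where $p\geqslant2$. It is {\em maximally complex} if $T_xM\cap JT_xM$ has complex dimension $p-1$ for every $x\in M$. It is {\em locally a boundary} if each of its points has a neighbourhood in $M$ which is the boundary of a smooth submanifold with boundary of $Y$, whose interior is a complex submanifold of dimension $p$.
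\end{defn}

A {\em holomorphic $p$-chain} is a locally finite sum, with integer coefficients, of irreducible analytic sets of dimension $p$. We say that $M$ {\em bounds a holomorphic chain} if there is a holomorphic $p$-chain $T$ of finite mass in $Y\smallsetminus M$ whose boundary $bT$, as a current on $Y$, equals $[M]$. When $M$ is a real hypersurface in a locally closed complex submanifold $V\subset Y$, one can ask for more. We say that $M$ can be {\em filled in} if there exist a normal complex space $\widehat V$ containing a neighbourhood of $M$ in $V$ as an open set, a holomorphic map $\widehat V\to Y$ extending the inclusion, and a relatively compact open subset of $\widehat V$ which has boundary $M$ and lies on one side of it.

Maximal complexity is necessary for all these properties. Conversely, a maximally complex $M$ is locally a boundary if it is real-analytic, since it is then a hypersurface in a complex submanifold. The same is true if its Levi form vanishes nowhere, by Lewy's theorem \cite{Le}, and more generally if it contains no germ of complex manifold of dimension $p-1$, by Tr\'epreau's theorem \cite{Tr}. What remains is a global problem.

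Harvey and Lawson solved it for $Y=\C^N$, where every maximally complex $M$ bounds a holomorphic chain \cite{HL1}. They extended this to submanifolds of $\CP^N$ which miss a linear subspace of dimension $N-p+1$ \cite{HL2}. For a general $M\subset\CP^N$, Dolbeault and Henkin \cite{DH} gave a necessary and sufficient condition, namely that a Cauchy-Radon transform of $M$ decompose into solutions of a shock wave equation. Other criteria of an analytic nature are due to Dinh \cite{Di} and Harvey-Lawson \cite{HL3}, and in K\"ahler manifolds to Sarkis \cite{Sa}. They leave open the question of when the conditions hold automatically, as they do in $\C^N$.

This question also arises in the compactification of abstract complex manifolds. Following Rossi \cite{Ro} and Andreotti-Siu \cite{AS}, one fills a hole by embedding a strip around it in $\C^N$ and extending the image. Marinescu and Dinh, who did so for hyperconcave ends, observed that embeddings in $\CP^N$ are easier to construct, but that no global Hartogs theorem was available there \cite[\S3]{MD}, \cite[Prob.\,1]{DH}. Our first result determines the dimensions in which such a theorem holds.

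\begin{theorem}\label{proj}
Let $M\subset\CP^N$ be locally a boundary. If $\dim_\R M>N$, then $M$ bounds a holomorphic chain. If moreover $M$ is a hypersurface in a locally closed complex submanifold, it can be filled in.

For every odd $d$ with $3\leqslant d\leqslant N$ there is a real-analytic maximally complex $M\subset\CP^N$ of dimension $d$ which bounds no holomorphic chain.
\end{theorem}

The range of dimensions is of the kind which occurs in Barth's theorem \cite{Ba}. In terms of the extension of analytic sets, the result reads as follows.

\begin{corollary}\label{hartogs}
Let $D\subset\CP^N$ be an open set with smooth boundary, and let $V$ be a closed complex submanifold of pure dimension $p\geqslant N/2+1$ of a neighbourhood $O$ of $bD$. Then there are holomorphic $p$-chains $T_+$ on $O\cup D$ and $T_-$ on $O\cup(\CP^N\smallsetminus D)$ such that $[V]=T_+-T_-$ on $O$.
\end{corollary}

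In the remaining dimensions a condition on the topology of $M$ is enough, and the ambient manifold need not be algebraic.

\begin{theorem}\label{main}
Let $(Y,\om)$ be a compact K\"ahler manifold and let $M\subset Y$ be locally a boundary, $\dim_\R M=2p-1\geqslant3$. Assume that the restriction of $\om^{p-1}$ to $M$ is exact, which is the case if $b_1(M)=0$. Then $M$ bounds a holomorphic chain. If moreover $M$ is a hypersurface in a locally closed complex submanifold, it can be filled in.
\end{theorem}

For $Y=\CP^N$ the hypothesis says that a generic linear subspace of dimension $N-p+1$ meets $M$ in a curve which is homologous to zero in $M$, with real coefficients. In \cite{HL2} this curve is required to be empty for some subspace. Theorem \ref{main} comes from the first part of the next result, which shows that submanifolds which do not bound are very special.

\begin{theorem}\label{obstr}
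Let $Y$ be a compact K\"ahler manifold, $V\subset Y$ a connected, locally closed complex submanifold of dimension $p\geqslant2$, and $M\subset V$ a compact, connected, oriented real hypersurface which cannot be filled in.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item There is a pluriharmonic function $u$ on a neighbourhood of $M$ in $V$ such that $\int_Md^cu\wedge\om^{p-1}>0$ for every K\"ahler form $\om$ on $Y$.
\item Any two holomorphic functions $F_1$, $F_2$ on $V$ satisfy $dF_1\wedge dF_2=0$.
\item Suppose that $V$ carries a non-constant holomorphic function, or that $b_1(M)=1$. Then almost every point of some neighbourhood of $M$ in $V$ lies on a germ of complex hypersurface of $V$ which is contained in a compact analytic subset of $Y$ of dimension $p-1$.
\end{enumerate}
\end{theorem}

Parts (ii) and (iii) should be compared with the results of Sarkis \cite{Sa}, who treats boundaries carrying a non-constant CR function by slicing. Our proofs use no integral formulas. We continue $V$ analytically as far as possible and study the ends of the resulting manifold by potential theory.

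The paper is arranged as follows. In \S\ref{metrics} we show that the analytic continuation of $V$ has a complete K\"ahler metric, and in \S\ref{functions} we construct pluriharmonic functions on complete K\"ahler manifolds. Theorem \ref{main} and Theorem \ref{obstr}\,(i) are proved in \S\ref{comp}. We prove Theorem \ref{proj} and Corollary \ref{hartogs} in \S\ref{sproj}, and the rest of Theorem \ref{obstr} in \S\ref{sobstr}.

\section{Existence of complete K\"ahler metrics}\label{metrics}

The natural candidate for a chain with boundary $M\subset V$ is the analytic continuation of one side of $V$. This continuation may be dense in $Y$, and the induced metric need not be complete. It is, however, locally the graph of a holomorphic map over its domain of existence, so Oka's theorem provides local plurisubharmonic functions which blow up at its boundary. We compare these functions, patch them together, and obtain a complete metric, as Grauert \cite{Gra} did for domains of holomorphy. The patching takes place on the Grassmann bundle of $Y$, because a bound on the slope of the graphs is needed for the comparison.

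Let $(Y,\om)$ be a compact K\"ahler manifold of dimension $N$. Denote by $\widehat\cG$ the set of all irreducible germs of $p$-dimensional analytic sets at points of $Y$, and by $f:\widehat\cG\to Y$ the map sending a germ to its base point. If $A\subset Y$ is a locally closed analytic set of pure dimension $p$, the points of its normalization are the irreducible components of the germs of $A$. Taking these normalizations as open charts, we make $\widehat\cG$ into a normal complex space, in general with uncountably many components. It is Hausdorff, since two distinct irreducible germs at a point have representatives whose intersection has dimension less than $p$. The smooth germs form an open subset $\cG$, on which $f$ is an immersion. The complement of $\cG$ is a nowhere dense analytic subset of $\widehat\cG$.

A connected, locally closed complex submanifold $V\subset Y$ of dimension $p$ is an open subset of $\cG$. We call the connected component $X$ of $\cG$ containing it the {\em analytic continuation} of $V$. It is a complex manifold, second countable because it carries the metric $f^*\om$.

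Let $G$ be the bundle of complex $p$-planes in $TY$. It is a compact K\"ahler manifold, and we fix a K\"ahler form $\om_G$ on it. The map $\Phi:X\to G$ which sends a germ to its tangent plane is a holomorphic immersion. We write $d^c=i(\db-\partial)$.

\begin{proposition}\label{complete}
There is a complete K\"ahler metric $\Omega$ on $X$ with $\Omega\geqslant\Phi^*\om_G$. In particular, the pull-back to $X$ of any smooth form on $G$ or on $Y$ is bounded with respect to $\Omega$.
\end{proposition}

Given $g\in G$, choose coordinates $(z,w)\in\C^p\times\C^{N-p}$ on $Y$, centred at the base point of $g$ and covering the closed ball of radius $4$, such that $g=\{dw=0\}$. Describing a plane by an equation $dw=A\,dz$, we obtain coordinates $\zeta=(z,w,A)$ on $G$, centred at $g$. Select finitely many such systems $\zeta_j=(z_j,w_j,A_j)$, set $B_j(t)=\{\abs{\zeta_j}<t\}\subset G$, and arrange that the balls $B_j(1)$ cover $G$. We regard $\zeta_j$ and $z_j$ also as maps on $X_j=\Phi^{-1}(B_j(3))$.

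The map $z_j:X_j\to\C^p$ is locally biholomorphic. Let $\delta_j$ be the boundary distance of this Riemann domain. Thus $\delta_j(x)$ is the largest radius of a ball about $z_j(x)$ on which $z_j$ has a holomorphic right inverse taking $z_j(x)$ to $x$. The function $\delta_j$ is continuous, and $0<\delta_j\leqslant3$.

\begin{lemma}\label{oka}
The function $-\log\delta_j$ is plurisubharmonic on $X_j$.
\end{lemma}

\begin{proof}
Consider the \'etale space over $\C^p$ of germs of holomorphic maps $w$ with values in $\C^{N-p}$. Each of its components is the domain of existence of a finite family of holomorphic functions, and hence is Stein by Oka's theorem \cite{Ok}. The map $\zeta=(z,w(z),w'(z))$ is holomorphic on this space, so the components of $\{\abs\zeta<3\}$ are Stein as well. Passing from a map to its graph identifies $X_j$ with a union of such components. On a Stein Riemann domain, minus the logarithm of the boundary distance is plurisubharmonic \cite{Ok}.
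\end{proof}

\begin{lemma}\label{compare}
There is $C\geqslant1$ such that $\delta_j\leqslant C\delta_k$ on $\Phi^{-1}\big(\overline{B_j(2)}\cap\overline{B_k(2)}\big)$ for all $j$, $k$.
\end{lemma}

\begin{proof}
Let $x$ lie in this set, put $\delta=\delta_j(x)$ and $a=z_j(x)$, and let $\sigma$ be the right inverse of $z_j$ on $\{\abs{z-a}<\delta\}$ with $\sigma(a)=x$. Since $\abs{\zeta_j\circ\sigma}<3$, the Schwarz lemma gives
\begin{equation}\label{schwarz}
\abs{\zeta_j(\sigma(z))-\zeta_j(x)}\leqslant6\,\abs{z-a}/\delta\,.
\end{equation}
For a plane $g\in B_j(3)\cap B_k(3)$ set $R(g)=dz_k|_g\circ(dz_j|_g)^{-1}$. This is a continuous function with values in $GL(p,\C)$, and the derivative of $z_k\circ\sigma$ is $R\circ\Phi\circ\sigma$ wherever the latter is defined. By \eqref{schwarz} and the compactness of $\overline{B_j(2)}\cap\overline{B_k(2)}$, there is $c\in(0,1)$, independent of $x$, such that for $\abs{z-a}<c\delta$
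\[
\Phi(\sigma(z))\in B_k(3),\qquad\norm{R(\Phi(x))^{-1}R(\Phi(\sigma(z)))-\operatorname{Id}}\leqslant1/2\,.
\]
Hence $z_k\circ\sigma$ is injective on $\{\abs{z-a}<c\delta\}$, and its image contains the ball about $z_k(x)$ of radius $c\delta/(2\norm{R(\Phi(x))^{-1}})$. The norm in the denominator is bounded independently of $x$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{complete}]
Choose $C_1$ with $3C_1>\log C$, and set
\[
\psi_j=-\log\delta_j-C_1\abs{\zeta_j}^2,\qquad\psi_0(x)=\max\{\psi_j(x):\Phi(x)\in\overline{B_j(2)}\}\,.
\]
If $\Phi(x)\in bB_j(2)\cap B_k(1)$, Lemma \ref{compare} gives
\[
\psi_j(x)\leqslant-\log\delta_k(x)+\log C-4C_1<\psi_k(x)\,.
\]
So $\psi_0$ is locally the maximum of a fixed collection of the $\psi_j$. It is therefore continuous, and by Lemma \ref{oka} it satisfies $dd^c\psi_0\geqslant-C_2\Phi^*\om_G$ for some $C_2>0$.

By Richberg's theorem \cite{Ri}, see also \cite{De}, there is a smooth function $\psi$ such that $\psi-\psi_0$ is bounded and $dd^c\psi\geqslant-(C_2+1)\Phi^*\om_G$. Since $\psi_0$ is bounded below, we may add a constant and assume $\psi\geqslant1$. Define
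\[
\Omega=(C_2+2)\Phi^*\om_G+dd^c(\psi-\log\psi)\,.
\]
As $dd^c(\psi-\log\psi)=(1-\psi^{-1})\,dd^c\psi+\psi^{-2}d\psi\wedge d^c\psi$, we have
\begin{equation}\label{lower}
\Omega\geqslant\Phi^*\om_G+d\log\psi\wedge d^c\log\psi\,.
\end{equation}

Let $\gamma:[0,1)\to X$ be a path of finite length for $\Omega$. By \eqref{lower}, $\psi$ is bounded along $\gamma$, and $\Phi\circ\gamma$ converges to a point of some $B_j(1)$. On a final segment of $\gamma$ the function $\delta_j$ is therefore bounded below by some $\delta>0$, and we may take this segment so short that its image under $z_j$ has length less than $\delta/2$. It then stays in a compact subset of $X_j$, so $\gamma$ converges. Thus $\Omega$ is complete.
\end{proof}

\section{Existence of pluriharmonic functions}\label{functions}

In this section $(X,\Omega)$ is any connected, complete K\"ahler manifold of dimension $p\geqslant2$, and $\norm{\,\cdot\,}$ denotes the $L^2$ norm. The use of pluriharmonic functions to study the ends of $X$ goes back to Gromov \cite{Gr1,Gr2}, Li \cite{Li}, Arapura-Bressler-Ramachandran \cite{ABR} and Napier-Ramachandran \cite{NR}. Their results rely on properties such as bounded geometry, non-parabolicity of the ends or the existence of a plurisubharmonic exhaustion. We cannot guarantee any of these for the metric of \S\ref{metrics}. We show that infinite volume is enough, and we prove an identity for the flux which holds for all bounded closed forms at once.

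We shall often use Gaffney's form of Stokes' theorem \cite{Ga}: if $E$ is an open subset of a complete oriented Riemannian manifold, with smooth compact (possibly empty) boundary, and $\gamma$ is a locally Lipschitz form on $\overline E$ such that $\gamma$ and $d\gamma$ are integrable, then $\int_Ed\gamma=\int_{bE}\gamma$.

Let $M\subset X$ be a compact, connected, oriented real hypersurface. Then $X\smallsetminus M$ has one or two components. We say that $M$ {\em bounds a finite volume} if there are two, and one of them has finite volume.

\begin{proposition}\label{dich}
Assume that $M$ does not bound a finite volume. Then there exist a closed holomorphic $1$-form $\eta\not\equiv0$ on $X$ and an open neighbourhood $U$ of $M$ such that:
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item $\re\eta$ is exact near $M$, and $\eta$ is square integrable on $U$;
\item either $U=X$, or $\re\eta=du$ on $X$ and $U=\{0<u<1\}$;
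\item for every smooth, closed, bounded form $\alpha$ of degree $2p-2$ on $X$,
\begin{equation}\label{flux}
\int_M\im\eta\wedge\alpha=\int_U\tfrac i2\,\eta\wedge\overline\eta\wedge\alpha\,.
\end{equation}
\end{enumerate}
\end{proposition}

Note that $\frac i2\eta\wedge\overline\eta=\re\eta\wedge\im\eta$, and that $2\partial u=du+i\,d^cu$ for real $u$. Fix a collar $M\times(-1,1)$ in which $M$ is oriented as the boundary of $M\times(-1,0]$. Let $\chi$ be a smooth function on the collar, equal to $0$ near $M\times\{-1\}$ and to $1$ near $M\times\{1\}$. Extend $\theta=d\chi$ by zero to $X$. Then $\int_X\theta\wedge\gamma=\int_M\gamma$ for every closed form $\gamma$ of degree $2p-1$.

\begin{proof}[Proof of Proposition \ref{dich} when $X\smallsetminus M$ is connected]
Let $\beta$ be the projection of $\theta$ on the orthogonal complement of $d\,\cC^\infty_0(X)$ in $L^2$. Then $\beta=\theta+\lim dh_j$ with $h_j\in\cC_0^\infty(X)$. The form $\beta$ is closed and coclosed, hence smooth. It has the same periods as $\theta$, since periods are computed by integration against closed forms with compact support. So $\beta$ is exact on the collar. Also $\beta\not\equiv0$, because some loop crosses $M$ exactly once.

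On a complete K\"ahler manifold the $(1,0)$-part of an $L^2$ harmonic form is $L^2$ harmonic, and hence closed \cite[\S1]{Gr2}. Thus $\eta=2\beta^{1,0}$ is closed and holomorphic, and $\re\eta=\beta$. The form $\gamma=\im\eta\wedge\alpha$ is closed and square integrable, so
\[
\int_X\beta\wedge\gamma=\int_X\theta\wedge\gamma+\lim\int_Xdh_j\wedge\gamma=\int_M\gamma\,.
\]
This is \eqref{flux} with $U=X$.
\end{proof}

Suppose now that $X\smallsetminus M$ has two components $E_-$ and $E_+$, both of infinite volume, with $M\times(-1,0)\subset E_-$. We extend $\chi$ to $X$ by $0$ and $1$, and we denote by $\one$ the characteristic function of $E_+$. Let $W^{1}(X)$ be the space of real functions $h$ with $h$, $dh\in L^2$. For $\eps>0$ the strictly convex functional
\[
u\longmapsto\norm{du}^2+\eps\norm{u-\one}^2
\]
has a unique minimizer $u_\eps$ on $\chi+W^1(X)$. Let $e_\eps>0$ be the minimum. We have
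\begin{equation}\label{EL}
(du_\eps,dh)+\eps(u_\eps-\one,h)=0\qquad\text{for all }h\in W^1(X)\,.
\end{equation}
Thus $\Delta u_\eps=\eps(u_\eps-\one)$, and $u_\eps$ is of class $\cC^1$. Moreover,
\begin{equation}\label{max}
0\leqslant u_\eps\leqslant1,\qquad u_\eps\leqslant\max_Mu_\eps\ \text{ on }E_-\,,\qquad u_\eps\geqslant\min_Mu_\eps\ \text{ on }E_+\,,
\end{equation}
since the truncations which enforce these inequalities do not increase the functional. Fix $x_0\in X$ and set
\[
v_\eps=\big(u_\eps-u_\eps(x_0)\big)/e_\eps\,.
\]

\begin{lemma}\label{est}
As $\eps\to0$,
\[
\sup\abs{\Delta v_\eps}\to0,\qquad\norm{dd^cv_\eps}\to0,\qquad(dv_\eps,\theta)\to1\,.
\]
For all $\eps>0$ and all real $a<b$,
\begin{equation}\label{trunc}
\int_{\{a<v_\eps<b\}}\abs{dv_\eps}^2\leqslant b-a\,.
\end{equation}
\end{lemma}

\begin{proof}
We first show that $\eps/e_\eps\to0$. Otherwise $e_\eps\leqslant C\eps$ along a sequence, so that $\norm{du_\eps}\to0$ and $\norm{u_\eps-\one}^2\leqslant C$. A subsequence of $u_\eps$ converges in $L^2_{\mathrm{loc}}$ to a constant $c$, and $c-\one\in L^2$ by Fatou's lemma. This is impossible, since $E_-$ and $E_+$ have infinite volume.

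By \eqref{max} and the definition of $e_\eps$, we have $\abs{\Delta v_\eps}\leqslant\eps/e_\eps$ and $\norm{\Delta v_\eps}^2\leqslant\eps/e_\eps$. Every real $(1,1)$-form $\sigma$ satisfies
\[
p(p-1)\,\sigma\wedge\sigma\wedge\Omega^{p-2}=\big((\Lambda\sigma)^2-\abs\sigma^2\big)\,\Omega^p,
\]
where $\Lambda$ is the contraction with $\Omega$. Take $\sigma=dd^cu$ with $u\in\chi+\cC_0^\infty(X)$. The left-hand side then has integral zero, because $d^cu$ has compact support. Hence $\norm{dd^cu}\leqslant C\norm{\Delta u}$, where $C$ depends only on the normalizations. On a complete manifold $\Delta$ is essentially self-adjoint \cite{St}, so $u_\eps-\chi$ is a limit of functions in $\cC^\infty_0(X)$ in the graph norm of $\Delta$. The inequality therefore holds for $u_\eps$, and $\norm{dd^cv_\eps}^2\leqslant C^2\eps/e_\eps\to0$.

Taking $h=u_\eps-\chi$ in \eqref{EL}, we find
\[
e_\eps=(du_\eps,\theta)+\eps(u_\eps-\one,\chi-\one)=(du_\eps,\theta)+O(\eps)\,,
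\]
so $(dv_\eps,\theta)\to1$.

Finally let $0\leqslant s<t\leqslant1$, and let $\kappa$ be the continuous function equal to $0$ on $[0,s]$, to $1$ on $[t,1]$, and affine on $[s,t]$. Then $h=\kappa(u_\eps)-u_\eps$ belongs to $W^1(X)$, and \eqref{EL} gives
\[
(du_\eps,d\kappa(u_\eps))+\eps(u_\eps-\one,\kappa(u_\eps)-\one)=e_\eps\,.
\]
The second term is non-negative. Hence $\int_{\{s<u_\eps<t\}}\abs{du_\eps}^2\leqslant(t-s)e_\eps$. By \eqref{max} this holds for all real $s<t$, which is \eqref{trunc}.
\end{proof}

The next lemma derives compactness from \eqref{trunc}. The device is the one used by Boccardo and Gallou\"et \cite{BG} for equations with measure data.

\begin{lemma}\label{limit}
Along some sequence $\eps\to0$, the functions $v_\eps$ converge in $\cC^1_{\mathrm{loc}}$ to a non-constant pluriharmonic function $v$ on $X$, which satisfies \eqref{trunc}.
\end{lemma}

\begin{proof}
Let $B\Subset X$ be a connected open set with smooth boundary containing $x_0$, and let $m_\eps$ be a median of $v_\eps$ on $B$. For $k>0$ the functions $\min\{k,(\pm(v_\eps-m_\eps))_+\}$ vanish on at least half of $B$, and their energy is at most $k$ by \eqref{trunc}. The Sobolev-Poincar\'e inequality on $B$, with some exponent $q>2$, yields
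\[
k^2\vol\big(B\cap\{\abs{v_\eps-m_\eps}\geqslant k\}\big)^{2/q}\leqslant Ck\,.
\]
These volumes are thus $O(k^{-q/2})$, so $v_\eps-m_\eps$ is bounded in $L^1(B)$. As $\Delta v_\eps$ is uniformly bounded, interior estimates bound $v_\eps-m_\eps$ in $\cC^{1,1/2}$ on compact subsets of $B$. Since $v_\eps(x_0)=0$, the same holds for $v_\eps$. A diagonal argument gives the limit $v$. By Lemma \ref{est} we have $dd^cv=0$ and $(dv,\theta)=1$, and \eqref{trunc} passes to the limit by Fatou's lemma.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{dich}]
A non-constant harmonic function attains neither its infimum nor its supremum. So we can choose $a$ and $b$ with
\[
\inf_Xv<a<\min_Mv\leqslant\max_Mv<b<\sup_Xv\,.
\]
Let $U=\{a<v<b\}$. Then $dv$ is square integrable on $U$, and so is the closed form $\gamma=d^cv\wedge\alpha$. We claim that
\begin{equation}\label{half}
\int_{U\cap E_-}dv\wedge\gamma=\int_M(v-a)\,\gamma\,.
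\end{equation}

On $\overline{E_-}$ put
\[
g=(v-a)_+\,,\qquad g_\eps=\min\{g,(v_\eps-a)_+\}\,,
\]
where $\eps$ is a small term of the sequence of Lemma \ref{limit}. By \eqref{max}, both $v$ and $v_\eps$ are less than $b$ on $E_-$. It follows that $g_\eps$ and $dg_\eps$ vanish almost everywhere outside $U$, and by \eqref{trunc} that $\norm{dg_\eps}^2\leqslant2(b-a)$.

Next, $v_\eps<a$ at some point of $X$, and $u_\eps\geqslant0$ there. Hence $-u_\eps(x_0)/e_\eps<a$, so $v_\eps-a\leqslant u_\eps/e_\eps$ everywhere. This shows that $g_\eps\in L^2(E_-)$. Gaffney's theorem now applies to $g_\eps\gamma$ and gives
\[
\int_{U\cap E_-}dg_\eps\wedge\gamma=\int_Mg_\eps\,\gamma\,.
\]
As $\eps\to0$, $g_\eps\to g$ locally uniformly, and so $dg_\eps\to dg$ weakly in $L^2$. This proves \eqref{half}.

The same argument on $E_+$, with $(b-v)_+$ and $1-u_\eps$ in place of $(v-a)_+$ and $u_\eps$, gives $\int_{U\cap E_+}dv\wedge\gamma=\int_M(b-v)\,\gamma$. Adding the two identities we obtain
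\[
\int_Udv\wedge d^cv\wedge\alpha=(b-a)\int_Md^cv\wedge\alpha\,.
\]
It remains to set $u=(v-a)/(b-a)$ and $\eta=2\partial u$.
\end{proof}

The following consequence plays the role of the cup product lemma of \cite{Gr1,ABR}.

\begin{corollary}\label{cup}
In the situation of Proposition \ref{dich}, let $\tau$ be a smooth, closed, bounded, semipositive $(1,1)$-form on $X$ whose restriction to $M$ is exact. Then $\eta\wedge\overline\eta\wedge\tau=0$ on $U$. In particular, if $\tau=i\sigma\wedge\overline\sigma$ for a holomorphic $1$-form $\sigma$, then $\eta\wedge\sigma=0$ on $X$.
\end{corollary}

\begin{proof}
Take $\alpha=\tau\wedge\Omega^{p-2}$ in \eqref{flux}. The left-hand side vanishes. So the positive form $i\eta\wedge\overline\eta\wedge\tau$ has trace zero on $U$, and hence vanishes there. The last assertion follows from the identity theorem.
\end{proof}

\section{The compactification}\label{comp}

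We now combine \S\ref{metrics} and \S\ref{functions} to prove Theorem \ref{main}. We use two structure theorems. A closed, locally rectifiable current of bidimension $(p,p)$ with integer multiplicities is a holomorphic $p$-chain if it is positive (King \cite{Ki}), or if its support has $(2p+1)$-dimensional Hausdorff measure zero (Harvey-Shiffman \cite{HS}). In particular, if $M$ can be filled in, then it bounds a holomorphic chain, namely the direct image of the filling, taken with the appropriate sign.

Let $M\subset V\subset Y$, where $Y$ is a compact K\"ahler manifold, $V$ is a connected, locally closed complex submanifold of dimension $p\geqslant2$, and $M$ is a compact, connected, oriented real hypersurface in $V$. Let $X\supset V$ be the analytic continuation of $V$, with the metric $\Omega$ of Proposition \ref{complete}.

\begin{lemma}\label{fill}
If $M$ bounds a finite volume in $(X,\Omega)$, then $M$ can be filled in.
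\end{lemma}

\begin{proof}
Let $E$ be a component of $X\smallsetminus M$ of finite volume. Take two disjoint parallel copies $M_1$, $M_2$ of $M$ in $V\smallsetminus\overline E$. They bound open sets $E_1$, $E_2\supset\overline E$ of finite volume. Since smooth forms on $Y$ pull back to bounded forms, $f_*[E_k]$ is a positive rectifiable current of finite mass. By Gaffney's theorem its boundary is $\pm[M_k]$. By King's theorem,
\[
A_k=\overline{f(E_k)}\smallsetminus M_k
\]
is an analytic subset of pure dimension $p$ of $Y\smallsetminus M_k$.

Write $Y=Y_1\cup Y_2$ with compact sets $Y_k\subset Y\smallsetminus M_k$. The part of the normalization of $A_k$ which lies over $Y_k$ is a compact subset of $\widehat\cG$. It contains $E\cap f^{-1}(Y_k)$, because each germ in this set is a local irreducible component of $A_k$. Hence the closure $K$ of $E$ in $\widehat\cG$ is compact.

Let $x\in K\smallsetminus M$ and let $B$ be a connected neighbourhood of $x$ in $\widehat\cG\smallsetminus M$. As $\widehat\cG$ is normal, $B\cap\cG$ is connected and dense in $B$. It meets $E$ and misses $M$, so it is contained in $E$, and $B\subset K$. Thus $K\smallsetminus M$ is a relatively compact open subset of $\widehat\cG$ with boundary $M$, and it coincides with $E$ near $M$. We take for $\widehat V$ the component of $\widehat\cG$ containing $V$, with the map $f$.
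\end{proof}

\begin{proof}[Proof of Theorem \ref{obstr}\,{\rm(i)}]
By Lemma \ref{fill}, $M$ does not bound a finite volume. Let $\eta$ be given by Proposition \ref{dich}, and write $\re\eta=du$ near $M$. Then $\eta=2\partial u$ there, so $u$ is pluriharmonic and $\im\eta=d^cu$. For any K\"ahler form $\om$ on $Y$ we may take $\alpha=f^*\om^{p-1}$ in \eqref{flux}, and the right-hand side is positive.
\end{proof}

A submanifold which is only locally a boundary need not lie in any $V$, and the side on which it bounds may vary from point to point. We push it slightly into the complex manifolds which it bounds.

\begin{lemma}\label{push}
Let $M\subset Y$ be locally a boundary. Then there exist a locally closed complex submanifold $V\subset Y$ of dimension $p$ and a real hypersurface $M'\subset V$, isotopic to $M$ in $Y$, with the following property: if $M'$ bounds a holomorphic chain, so does $M$.
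\end{lemma}

\begin{proof}
Let us call a submanifold with boundary $W$ as in Definition \ref{def} a {\em piece}. At a boundary point $x$ its tangent space is complex by continuity, so it equals $T_xM+JT_xM$. The real line bundle $(TM+JTM)/TM$ is orientable. Hence there is a smooth real function $\rho$ near $M$ in $Y$ which vanishes on $M$ and whose differential vanishes nowhere on this line bundle. Let $\pi$ be a smooth retraction of a neighbourhood of $M$ onto $M$. The map $(\pi,\rho)$ sends a neighbourhood of $x$ in $W$ diffeomorphically onto a neighbourhood of $(x,0)$ in $M\times[0,\infty)$ or in $M\times(-\infty,0]$. We call $W$ positive or negative at $x$ accordingly.

In suitable coordinates at $x$, $M$ is a graph over a real hypersurface $M_0\subset\C^p$. A piece is then the graph of a holomorphic map on one side of $M_0$, with boundary values prescribed by $M$. By boundary uniqueness, two pieces of the same sign coincide near $x$. By Morera's theorem, two pieces of opposite signs together form a complex submanifold near $x$.

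Let $P_+$ and $P_-$ be the open sets of points of $M$ which admit a positive and a negative piece respectively. Choose open sets $P'_\pm\Subset P_\pm$ which still cover $M$. By compactness and the preceding paragraph, for small $\eps>0$ the local inverses of $(\pi,\rho)$ glue to a section $\sigma$ of $(\pi,\rho)$ over
\[
S=\big(P'_+\times[0,\eps)\big)\cup\big(P'_-\times(-\eps,0]\big)\,.
\]
The image $V$ of the interior of $S$ is a locally closed complex submanifold.

Choose a smooth function $\lambda:M\to(-\eps,\eps)$ which is negative outside $P'_+$ and positive outside $P'_-$. Its graph lies in the interior of $S$. Put $H(s,x)=\sigma(x,s\lambda(x))$ for $0\leqslant s\leqslant1$, and $M'=H(\{1\}\times M)\subset V$. The map $H$ is a smooth isotopy. Locally it takes values in a piece or in $V$, so the rectifiable current $T_0=H_*\big[[0,1]\times M\big]$ has bidimension $(p,p)$. Its boundary is $[M']-[M]$.

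If $T'$ is a holomorphic chain with $bT'=[M']$, then $T=T'-T_0$ satisfies $bT=[M]$. It is rectifiable, of bidimension $(p,p)$ and of finite mass, and its support has $(2p+1)$-dimensional measure zero. By the Harvey-Shiffman theorem it is a holomorphic chain in $Y\smallsetminus M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $M$ is a hypersurface in a locally closed complex submanifold $V$, which we may take connected. If $u$ is pluriharmonic near $M$ in $V$, then $d^cu$ is closed, so $\int_Md^cu\wedge\om^{p-1}=0$ by hypothesis. By Theorem \ref{obstr}\,(i), $M$ can be filled in. The hypothesis is invariant under isotopy, so the general case follows from Lemma \ref{push}. Finally, $b_1(M)=0$ implies $H^{2p-2}(M,\R)=0$ by Poincar\'e duality.
\end{proof}

\begin{remark}[The K\"ahler condition]
Theorem \ref{main} has no analogue for general compact complex manifolds. The unit sphere of $\C^2$ embeds in the Hopf surface $(\C^2\smallsetminus\{0\})/(z\sim2z)$ as a simply connected real-analytic hypersurface which is not even homologous to zero.
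\end{remark}

\section{Boundaries in the projective space}\label{sproj}

To prove Theorem \ref{proj} we must exclude the form $\eta$ of Proposition \ref{dich} without any information on the topology of $M$. We restrict $\eta$ to the locus where a holomorphic vector field $\xi$ of $\CP^N$ is tangent to $X$. The positivity of the normal bundle shows that its flux does not vanish there. On the other hand, this locus carries the holomorphic function $\eta(\xi)$, and if its dimension is at least two we obtain a contradiction with Corollary \ref{cup}.

Let $f:X\to\CP^N$ be the analytic continuation of a connected, locally closed submanifold of dimension $p$. Set
\[
r=N-p,\qquad m=p-r=2p-N\,.
\]
The hypothesis $2p-1>N$ means that $m\geqslant2$. Let $\cN=f^*T\CP^N/TX$ be the normal bundle, which has rank $r$, and let $\mathfrak g=H^0(\CP^N,T\CP^N)$. Each $\xi\in\mathfrak g$ defines a section $s_\xi$ of $\cN$, and these sections generate $\cN$. By Sard's theorem, for almost every $\xi$ the section $s_\xi$ is transverse to zero. Its zero set $Z_\xi$ is then a closed complex submanifold of $X$ of dimension $m$, possibly empty. Along $Z_\xi$ the field $\xi$ is a holomorphic section of $TX$. So a holomorphic $1$-form $\eta$ on $X$ defines a holomorphic function $F_\xi=\eta(\xi)$ on $Z_\xi$.

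\begin{lemma}\label{generic}
Assume that $m\geqslant2$ and $\eta\not\equiv0$. Then for almost every $\xi$, the $2$-form $\eta|_{Z_\xi}\wedge dF_\xi$ does not vanish identically on any component of $Z_\xi$.
\end{lemma}

\begin{proof}
The set $\cZ=\{(x,\xi):s_\xi(x)=0\}$ is a holomorphic vector bundle over $X$, so it is a connected manifold. The points where the projection $\cZ\to\mathfrak g$ is a submersion form the complement $\cZ_0$ of an analytic subset. On $\cZ_0$ the forms $\eta|_{Z_\xi}\wedge dF_\xi$ define a holomorphic section of the bundle of $2$-forms along the fibres. It suffices to find one point of $\cZ_0$ where this section does not vanish. Indeed, $\cZ_0$ is connected, so the zero set then has measure zero, and we conclude by Fubini's theorem.

Take $x$ with $\eta_x\neq0$. Choose affine coordinates centred at $f(x)$, with basis $e_1,\dots,e_N$, such that $T_xX$ is spanned by $e_1,\dots,e_p$ and $\eta_x$ is the restriction of $e_1^*$. Let $\xi$ be the linear vector field $z\mapsto Az$, where
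\[
Ae_2=e_1,\qquad Ae_{m+j}=e_{p+j}\quad(1\leqslant j\leqslant r),
\]
and $A$ annihilates the other basis vectors. This definition makes sense because $m\geqslant2$. Since $\xi$ vanishes at $f(x)$, the derivative of $s_\xi$ at $x$ is $v\mapsto Av\bmod T_xX$. It is surjective, with kernel spanned by $e_1,\dots,e_m$. So $(x,\xi)\in\cZ_0$. On this kernel $dF_\xi(v)=\eta_x(Av)=e_2^*(v)$, and therefore $\eta\wedge dF_\xi=e_1^*\wedge e_2^*\neq0$.
\end{proof}

\begin{proposition}\label{barth}
If $m\geqslant2$, every compact, connected, oriented real hypersurface $M\subset X$ bounds a finite volume in $(X,\Omega)$.
\end{proposition}

\begin{proof}
Suppose not, and let $\eta$ and $U$ be given by Proposition \ref{dich}. Let $\om$ be the Fubini-Study form in the class $c_1(\cO(1))$. We use the same letter for its pull-backs.

We have $\cN=\Phi^*Q$, where $Q$ is the tautological quotient bundle on $G$. By the Euler sequence, $Q\otimes\cO(-1)$ is generated by global sections. Its Chern classes are therefore represented by smooth closed positive forms $\gamma_0=1,\gamma_1,\dots,\gamma_r$ on $G$, namely the pull-backs of the invariant Chern forms of the universal quotient bundle of a Grassmannian. Since $c_r(Q)=\sum_j[\gamma_j\wedge\om^{r-j}]$, the class $c_r(\cN)\cup[\om]^{m-1}$ is represented by
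\[
\alpha=\Phi^*\sum_{j=0}^r\gamma_j\wedge\om^{p-1-j}\,.
\]
This form is closed and bounded, and $\alpha\geqslant\om^{p-1}$. By \eqref{flux}, $\int_M\im\eta\wedge\alpha>0$.

Choose $\xi$ satisfying Lemma \ref{generic} and such that both $s_\xi$ and $s_\xi|_M$ are transverse to zero. Then $M_\xi=M\cap Z_\xi$ is a compact oriented real hypersurface in $Z_\xi$. In $M$ it is Poincar\'e dual to $c_r(\cN)$. Hence
\[
\int_{M_\xi}\im\eta\wedge\om^{m-1}=\int_M\im\eta\wedge\alpha>0\,,
\]
and some component $M_1$ of $M_\xi$ satisfies
\begin{equation}\label{nonzero}
\int_{M_1}\im\eta\wedge\om^{m-1}\neq0\,.
\end{equation}
Let $Z$ be the component of $Z_\xi$ containing $M_1$. From now on all forms are restricted to $Z$, and we write $F=F_\xi$. As $Z$ is closed in $X$, the K\"ahler metric
\[
\Omega_1=\Omega+i\,\eta\wedge\overline\eta+i\,dF\wedge d\overline F
\]
is complete on $Z$. The forms $\om$, $\eta$ and $dF$ are bounded with respect to it.

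By Gaffney's theorem and \eqref{nonzero}, $M_1$ does not bound a finite volume in $(Z,\Omega_1)$. Since $\dim Z=m\geqslant2$, Proposition \ref{dich} applies to $(Z,\Omega_1)$ and $M_1$. It yields a closed holomorphic $1$-form $\eta_1\not\equiv0$ on $Z$. The form $i\,dF\wedge d\overline F$ is exact. The form $i\,\eta\wedge\overline\eta=2\re\eta\wedge\im\eta$ is exact on $M_1$, because $\re\eta$ is exact near $M$. Corollary \ref{cup} gives
\[
\eta_1\wedge dF=0,\qquad\eta_1\wedge\eta=0\,.
\]
Thus $\eta\wedge dF=0$ on $Z$, contrary to the choice of $\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{proj}]
If $M$ is a hypersurface in a locally closed complex submanifold, it can be filled in by Proposition \ref{barth} and Lemma \ref{fill}. The general case of the first assertion follows from Lemma \ref{push}.

For the second assertion write $d=2p-1$. We construct $M$ in a linear subspace $\CP^{2p-1}\subset\CP^N$, with homogeneous coordinates $[x:y]$, where $x,y\in\C^p$. Let $g(t)=t+\eps\exp(t+1/t)$, with $\eps>0$ so small that $g$ is injective on an annulus $R$ about the unit circle. Let $\Theta(t)$ be the diagonal $p\times p$ matrix with entries $g(t),t,\dots,t$, and define
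\[
\iota:\C^*\times\CP^{p-1}\longrightarrow\CP^{2p-1},\qquad\iota(t,[x])=[x:\Theta(t)x]\,.
\]
For distinct $t,t'\in R$ the matrices $\Theta(t)-\Theta(t')$ and $\Theta'(t)$ are invertible. So $\iota$ embeds $R\times\CP^{p-1}$ as a locally closed submanifold $V$. Let $V_-$, $M$ and $V_+$ be the parts of $V$ where $\abs t<1$, $\abs t=1$ and $\abs t>1$. Then $M$ is real-analytic and maximally complex. We orient it as the boundary of $V_-$.

Suppose that $bT=[M]$ for a holomorphic chain $T$. Near $M$ the current $T-[V_-]$ is closed, so it is a holomorphic chain by the Harvey-Shiffman theorem. If $k$ is its multiplicity along $V$, then $T$ has multiplicity $k+1$ along $V_-$ and $k$ along $V_+$. Hence $\supp T$ contains $V_-$ or $V_+$. The two cases are treated in the same way, and we assume the first. On the connected set $\{0<\abs t<1\}\times\{x_2\neq0\}$ the map $\iota$ is injective and avoids $M$, since $t=y_2/x_2$. By the identity theorem the image of this set lies in $\supp T$. As $T$ has finite mass,
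\begin{equation}\label{finitevol}
\int_{\{0<\abs t<1\}\times\CP^{p-1}}\iota^*\om^p<\infty\,.
\end{equation}

A generic linear subspace of codimension $p$ in $\CP^{2p-1}$ has an equation $y=Bx$. It meets $\iota(\{t\}\times\CP^{p-1})$ when $\det(\Theta(t)-B)=0$. Apart from finitely many $t$, this equation reads $g(t)-q(t)=b_{11}$, where $q$ is a rational function which depends only on the entries of $B$ other than $b_{11}$. The function $g-q$ has an essential singularity at $0$. By Picard's theorem there are infinitely many solutions in the punctured disc, for all values of $b_{11}$ but at most one. By Crofton's formula this contradicts \eqref{finitevol}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{hartogs}]
By Sard's theorem there is an open set $D'$ with smooth boundary transverse to $V$, such that $\overline D\subset D'\Subset O\cup D$. Let $M=V\cap bD'$, oriented as the boundary of $V\cap D'$. It is compact, of dimension $2p-1>N$. Applying Theorem \ref{proj} to its components, we obtain a holomorphic chain $T$ with $bT=[M]$. The currents
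\[
T_+=T+[V\smallsetminus\overline{D'}]\ \text{ on }O\cup D,\qquad T_-=T-[V\cap D']\ \text{ on }O\cup(\CP^N\smallsetminus D)
\]
are closed. By the Harvey-Shiffman theorem they are holomorphic chains, and their difference on $O$ is $[V]$.
\end{proof}

\section{Boundaries which cannot be filled in}\label{sobstr}

The example in \S\ref{sproj} is a family of compact subvarieties parametrized by a circle. We now show that such subvarieties appear whenever $M$ cannot be filled in and there is a non-constant holomorphic function near it.

\begin{proof}[Proof of Theorem \ref{obstr}\,{\rm(ii)} and {\rm(iii)}]
Let $F_1$, $F_2$ be holomorphic on $V$. We replace $Y$ by $Y\times\CP^1\times\CP^1$ and $V$ by the graph of $(F_1,F_2)$. A filling for the graph would be a filling in $Y$, so $M$ still cannot be filled in. Let $X$ be the analytic continuation of the graph. The functions $F_k$ extend to holomorphic maps $X\to\CP^1$. By Lemma \ref{fill} we may apply Proposition \ref{dich}, which gives $\eta$ and $U$. The pull-back by $F_k$ of the Fubini-Study form is bounded, and it is exact on $M$ since $F_k(M)\subset\C$. Corollary \ref{cup} shows that $\eta\wedge dF_k=0$ for $k=1,2$. This proves (ii).

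For (iii) suppose first that $b_1(M)=1$, and let $u$ be as in (i). On a collar of $M$ the periods of $2\partial u$ form a cyclic subgroup of $i\R$. Hence $\exp\big(c\int2\partial u\big)$ is a non-constant holomorphic function on the collar for a suitable real $c\neq0$. After shrinking $V$ we may therefore assume in both cases that it carries a non-constant holomorphic function $F$.

We apply the first paragraph with $F_1=F_2=F$. Where $F$ is finite and $dF\neq0$ we have $\eta=\lambda\,dF$ with $\lambda$ holomorphic. Since $\eta$ is closed, $\lambda$ is locally constant on the fibres of $F$. Recall that $\eta$ is square integrable on $U$. By the theorems of Sard and Fubini, almost every $t\in\C$ is a regular value of $F:X\to\CP^1$ such that $\lambda$ does not vanish on $F^{-1}(t)$ and
\[
\int_{U\cap F^{-1}(t)}\abs\lambda^2\,\Omega^{p-1}<\infty\,.
\]
Let $L$ be a component of such a fibre which meets $U$. As $\eta$ restricts to zero on $L$, Proposition \ref{dich}\,(b) shows that $L\subset U$. Thus $L$ is a complete K\"ahler manifold of finite volume. By Gaffney's theorem $f_*[L]$ is closed, and by King's theorem its support is a compact analytic set of dimension $p-1$. This set lies in $Y\times\{(t,t)\}$, which we identify with $Y$. Almost every point of $U\cap V$ lies on such an $L$, and (iii) follows.
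\end{proof}

\begin{remark}[The remaining cases]
Some hypothesis is needed in (iii). If $Y$ is a two-dimensional complex torus without curves, a real subtorus of dimension three is not homologous to zero, so it cannot be filled in. We do not classify the submanifolds which cannot be filled in and have no non-constant holomorphic function near them. Nor does our method apply to smooth maximally complex submanifolds which are not locally boundaries. By Tr\'epreau's theorem these must contain germs of complex manifolds of dimension $p-1$.
\end{remark}

\end{document}
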